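\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}}

\title[Quantisation of melting rates]{On the quantisation of melting rates for the non radial Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ice which disappears at a point in the one-phase or two-phase Stefan problem, in any dimension $n\ge2$, with no symmetry and no sign condition on the temperature of the water. If the ice recedes and stays comparable to a ball, we prove that it is asymptotically an ellipsoid. For the Cauchy problem its radius $\la$ obeys one of the discrete laws found by Herrero and Vel\'azquez for special radial solutions. In the plane, with $\tau$ the time left before melting, these are
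$$
\la\sim c\,\tau^{\frac12}e^{-\sqrt{|\log\tau|/2}}\qquad\text{or}\qquad
\la\sim c\,\tau^{\frac{k+1}2}|\log\tau|^{-\frac{k+1}{2k}},\quad k\in\mathbb N^*,
$$
and we compute the first constant. In particular, this list contains every radial melting solution of the one-phase Cauchy problem. For weak solutions of the two-phase problem we remove the assumption that the ice recedes, and show that only the first law occurs and that it is stable under non radial perturbations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Fix $n\ge2$ and $\kappa>0$. The Stefan problem for a temperature $u$ and an ice fraction $\theta\in[0,1]$ is the conservation law
\begin{equation}\label{stefan}
\pa_te=\Delta u,\qquad e=u-\Theta,\qquad \Theta=\theta\,\big(1+(1-\kappa)u\big).
\end{equation}
Suppose that $\theta$ is the indicator function of a smoothly moving body $K(t)$, and that $u=0$ on $\pa K(t)$. Then \eqref{stefan} says that $u_t=\Delta u$ outside $K(t)$, that $\kappa u_t=\Delta u$ inside, and that $\pa K(t)$ moves along its outer normal $\nu$ with velocity $\pa_\nu u|_{\rm ice}-\pa_\nu u|_{\rm water}$. The one-phase problem is the case $u\equiv0$ in $K(t)$.

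\subsection{Two classes of solutions}

We work in $\overline{B_1}\times[-T,0)$. The temperature is bounded and continuous, and the ice $K(t)$ is a compact subset of $B_{1/2}$. By a {\it solution} we mean a member of one of two classes.

\smallskip\noindent{\it Receding solutions.} These are the classical solutions just described for which $K(t)$ is nonincreasing in $t$ and $u\le0$ in $K(t)$. Outside $K(t)$ the temperature may change sign, so the water may be undercooled.

\smallskip\noindent{\it Enthalpy solutions.} These are the usual weak solutions of the two-phase problem: $\nabla u\in L^2_{\rm loc}$, $\theta=1$ on $\{u<0\}$, $\theta=0$ on $\{u>0\}$, and \eqref{stefan} holds in distributions. The continuity of $u$ is automatic in the interior \cite{CE}. We take $\theta$ weakly continuous in time and set $K(t)=\{u(\cdot,t)\le0\}$. No regularity or monotonicity of $K(t)$ is assumed.

\smallskip
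The {\it radius} of the ice is the continuous function $\la$ defined by $|B_1|\la(t)^n=\int\theta(x,t)\,dx$. We say that a solution {\it melts roundly} at $(0,0)$ if $\la>0$, $\la(t)\to0$ as $t\to0$, and there is $\Lambda\geq1$ such that
\begin{equation}\label{round}
\theta(\cdot,t)=1\ \text{ on } B_{\la(t)/\Lambda},\qquad K(t)\subset\overline{B}_{\Lambda\la(t)}\qquad\text{for all } t\in[-T,0).
\end{equation}
The definition at another point is obtained by translation. We speak of the {\it Cauchy problem} when $u$ is bounded and solves \eqref{stefan} in all of $\RR^n\times[-T,0)$, with no ice other than $K(t)$.

\subsection{Previous results on melting}

Herrero and Vel\'azquez \cite{HV} constructed a sequence of radial one-phase solutions whose radii vanish at rates indexed by $k\in\mathbb N$. Those with $k\ge1$ are undercooled. Had\v zi\'c and Rapha\"el \cite{HR} gave a spectral construction in the plane, showing that the regime $k=0$ is stable, and the regime $k$ has codimension $k$, among radial data. Dimension three is treated in \cite{Z}. Two main problems are left open in \cite{HR}: non radial stability, and a complete description of the flow for small data. Formal expansions predict that non radial ice becomes an ellipsoid \cite{AHV,MKR}.

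Two recent works concern general solutions with positive water temperature. Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT}, building on \cite{FRS}, consider non radial one-phase solutions at nondegenerate singular points. They obtain upper and lower bounds which in the plane have the form $\tau^{1/2}\exp(-|\log\tau|^{1/2\pm\delta})$. Kriventsov and Weiss \cite{KW} consider radial solutions with one or two phases. They prove the law $k=0$ for $n\ge3$, and for $n=2$ up to an error $o(\sqrt{|\log\tau|})$ in the exponent.

These works leave open whether the list of \cite{HV,HR} is exhaustive, even for radial solutions. They also do not treat non radial melting with two phases, where there is no obstacle problem to work with.

\subsection{Main results}

We write $\tau=-t$. For an ellipsoid $E$ centred at the origin, $U_E$ is its Newtonian potential, with $-\Delta U_E=\chi_E$. If $n=2$, $c_E$ is the arithmetic mean of the two semi-axes. Euler's constant is denoted by $\gamma$.

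\begin{theorem}[Classification of melting]\label{T1}
Let a solution melt roundly at $(0,0)$, and let $\la(t)\zeta(t)$ be the centre of mass of $\theta(\cdot,t)$.

\noindent\underline{\em 1. Shape}: there is an ellipsoid $E$, centred at $0$ and with $|E|=|B_1|$, such that as $t\to0$
$$
\big\|\theta(\la(t)\,\cdot\,,t)-\chi_{E+\zeta(t)}\big\|_{L^1}\to0,\qquad
d_{\rm Hausdorff}\big(K(t)/\la(t),\,E+\zeta(t)\big)\to0 .
$$
\noindent\underline{\em 2. Rates}: exactly one of the following holds. Either $(k=0)$
\begin{equation}\label{law0}
\la(t)\sim\begin{cases}
\dfrac{2e^{-(1+\gamma)/2}}{c_E}\;\tau^{\frac12}\,e^{-\sqrt{|\log\tau|/2}},&n=2,\\[3mm]
\Big(\dfrac{4(4\pi)^{n/2}U_E(0)}{n(n-2)|B_1|}\Big)^{\frac1{n-2}}\tau^{\frac12}\,|\log\tau|^{-\frac1{n-2}},&n\ge3;
\end{cases}
\end{equation}
or there are an integer $k\ge1$ and a constant $c>0$ such that
\begin{equation}\label{lawk}
\la(t)\sim\begin{cases}
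c\,\tau^{\frac{k+1}2}|\log\tau|^{-\frac{k+1}{2k}},&n=2,\\
c\,\tau^{\frac{k+1}2},&n\ge3;
\end{cases}
\end{equation}
or $(k=\infty)$ $\la(t)=O(\tau^N)$ for all $N$. If $k<\infty$, then $\zeta(t)$ has a limit, which is $0$ unless $n\ge3$ and $k$ is odd.

\noindent\underline{\em 3. Finite order}: for the Cauchy problem, $k<\infty$.
\end{theorem}

In the radial class all the geometric hypotheses can be dropped.

\begin{corollary}[Radial melting]\label{C1}
Let $u$ be a bounded radial classical solution of the one-phase problem in $\{|x|>\la(t)\}$, $-T<t<0$, and assume that $\la(t)\to0$ as $t\to0$. Then $\la$ obeys \eqref{law0} with $E=B_1$, or \eqref{lawk}.
\end{corollary}

\noindent{\it Comments on the result.}

\smallskip\noindent{\it 1. The list is exact.} Every finite $k$ is attained by a radial solution \cite{HV,HR}. Corollary \ref{C1} applies to every $H^2$ solution in the sense of \cite{HR} which melts in finite time, whatever the size or sign of the data. It therefore answers the melting part of the second problem of \cite{HR} in the radial class.

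\smallskip\noindent{\it 2. The constants.} For the ball and $n\ge3$ we have $U_E(0)=1/(2(n-2))$, and \eqref{law0} agrees with \cite{KW}. For $n=2$, \eqref{law0} identifies the $O(1)$ term in the exponent of \cite{HR}.

\smallskip\noindent{\it 3. What is not covered.} Condition \eqref{round} involves no smallness and no rate, but it excludes ice which degenerates to a needle or a sheet. We say nothing about such singularities. We do not construct non radial solutions with $k\ge1$, and we do not decide whether $k=\infty$ occurs for local solutions.

\medskip
Our second theorem shows that, for the two-phase problem, round melting is an open condition.

\begin{theorem}[Universality and non radial stability]\label{T2}
Let $(u,\theta)$ be an enthalpy solution which melts roundly at $(0,0)$.

\noindent\underline{\em 1. Universality}: the radius obeys \eqref{law0}, and $\zeta(t)\to0$.

\noindent\underline{\em 2. Stability}: assume that the solution is defined on $\overline{B_1}\times[-T,T]$, with $u>0$ for $t>0$. For all $\rho_0,\eps>0$ there is $\delta>0$ with the following property. Let $(\tilde u,\tilde\theta)$ be an enthalpy solution on the same cylinder with
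$$
\sup|\tilde u-u|\le\delta,\qquad \tilde\theta(\cdot,-T)=1\ \text{ on }B_{\rho_0}.
$$
Then $(\tilde u,\tilde\theta)$ melts roundly at a point $(\tilde x,\tilde T)$ with $|\tilde x|+|\tilde T|\le\eps$, and has no ice afterwards. It obeys \eqref{law0} with $\tau=\tilde T-t$, and its ellipsoid is within distance $\eps$ of that of $(u,\theta)$.
\end{theorem}

A radial solution whose ice is a ball satisfies \eqref{round} trivially. Theorem \ref{T2} thus describes all small non radial perturbations of the solutions in \cite{KW} and of the stable solutions in \cite{HR}. This answers the first problem of \cite{HR}, with two phases and in all dimensions. The condition on $\tilde\theta$ only rules out water hidden at the centre of the ice. It is automatic, for small $\rho_0$ and $\delta$, if $u(0,-T)<0$.

\subsection*{Notations}
We set $\omega=|B_1|$ and $G(y,\rho)=(4\pi\rho)^{-n/2}e^{-|y|^2/4\rho}$. We write $a\approx b$ if $a\lesssim b\lesssim a$, and $a\sim b$ if $a/b\to1$. An error $O(\la^N)$ is understood to hold for every $N$. A positive function $S$ is {\it slowly varying} if $S(\sigma)/S(\tau)\to1$ as $\tau\to0$, uniformly for $\sigma\in[\tau,2\tau]$. Such a function satisfies $S(\sigma)/S(\tau)\lesssim_\eps\max(\sigma/\tau,\tau/\sigma)^\eps$ near $0$, for every $\eps>0$.

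\subsection{Strategy of the proof}\

\step1 An approximate obstacle problem. We use the time primitive $w$ of $u$, as in \cite{Du}. With two phases, $w$ does not vanish on the ice. However, the ice is so small that its temperature is $O(\la^N)$. After subtraction of a harmonic polynomial, $w$ is $O(\la^3)$ on the ice, up to a refrozen part of negligible volume.

\step2 Shape. At the scale $\la$ the limits of $w$ are stationary, so the limits of the ice are ellipsoids. We write $w=f+V$, where $f$ is smooth and $V$ is the heat potential of the ice. The traceless part of $D^2G$ is much smaller than $\pa_\rho G$ on the ice, and $\pa_\rho G$ has a sign there. Boundedness of the temperature therefore prevents the ellipsoid from drifting.

\step3 Quantisation. At the origin, $w=f+V$ becomes a Volterra equation for $\la$ with smooth right-hand side. Closing a heat potential representation in this way is the idea of \cite{KW}, who apply it to radial temperatures at leading order. We expand the equation to all orders. The Taylor coefficients of $V$ are essentially moments of the volume of the ice. The rate is fixed by the first coefficient which either fails to match that of $f$ or diverges. If all of them match, positivity of the volume makes them grow too fast for $f$ to be analytic.

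\step4 Stability. For enthalpy solutions we upgrade the convergence to inner and outer inclusions. These improve the constant in \eqref{round}, and a continuity argument closes.

\subsection{Plan of the paper}
Section \ref{S2} contains the a priori bounds and section \ref{S3} the convergence to an ellipsoid. In section \ref{S4} we complete the proof of Theorem \ref{T1} and deduce Corollary \ref{C1}. Theorem \ref{T2} is proved in section \ref{S5}. Two local lemmas are placed in Appendix \ref{app}.

\section{A priori bounds near the melting point}\label{S2}

In sections \ref{S2}--\ref{S4} the solution melts roundly at $(0,0)$. We may decrease $T$ when convenient.

\subsection{Size of the ice and of its temperature}

Write $u=v-z$ with $z=-u\chi_K\ge0$, so that
$$
e=v-\kappa z-\theta,\qquad \Theta=\theta+(\kappa-1)z .
$$
The functions $v^\pm$ are continuous, and caloric where they are positive. Hence they are subcaloric. Likewise $z$, extended by zero, is a subsolution of $\kappa\pa_t-\Delta$, so
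\begin{equation}\label{zdecay}
\sup z(t)\le\sup z(s)\cdot\sup e^{(t-s)\Delta/\kappa}\chi_{B_{\Lambda\la(s)}},\qquad s\le t .
\end{equation}
For an enthalpy solution $v=u^+$, and \eqref{stefan} gives
\begin{equation}\label{nu}
\begin{gathered}
\theta(t)-\theta(s)=\nu^-_{s,t}-\nu^+_{s,t},\\
\nu^+_{s,t}=\Delta\int_s^tv-v(t)+v(s),\qquad \nu^-_{s,t}=\Delta\int_s^tz-\kappa z(t)+\kappa z(s).
\end{gathered}
\end{equation}
These are nonnegative measures in $x$, additive with respect to the time interval. The mass of $\nu^-_{s,t}$ is at most $\kappa\int z(s)$.

\begin{lemma}[Speed of melting]\label{Lspeed}
For $s\le t$, with $C$ depending only on $n,\kappa,\Lambda$ and $\sup|u|$,
\begin{equation}\label{mono}
\la(t)^n\le\big(1+C\sup z(s)\big)\la(s)^n,
\end{equation}
\begin{equation}\label{speed}
\la(s)^2\le C\big(\la(t)^2+t-s\big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound is trivial for receding solutions, and follows from \eqref{nu} for enthalpy solutions. For the second, put $\rho=\la(s)/\Lambda$. We may assume $t-s\le c\rho^2$ with $c$ small. On $B_\rho$ we have $e(s)\le-1$ and $v^-(s)=0$. Since $v^-$ is bounded and subcaloric, $v^-(t)\le1/4$ on $B_{\rho/2}$. Hence $e(t)\ge-1/4-C\chi_{K(t)}$ there. Testing \eqref{stefan} against a bump of mass one in $B_{\rho/2}$ gives
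$$
\tfrac34\le C(t-s)\rho^{-2}+C\la(t)^n\rho^{-n},
$$
and so $\la(t)\gtrsim\rho$.
\end{proof}

\begin{lemma}[Continuity at the melting point]\label{Lcont}
$u(x,t)\to0$ as $(x,t)\to(0,0)$.
\end{lemma}

\begin{proof}
Letting $t\to0$ in \eqref{speed} gives $\la(s)^2\lesssim|s|$. By \eqref{zdecay}, $\sup z(s/2)\le(1-c)\sup z(s)$, so $\sup z\to0$.

Let $m_\pm$ be the upper limits of $v^\pm$ at $(0,0)$. For $\eps>0$, the function $m_\pm+\eps-v^\pm$ is nonnegative and supercaloric near $(0,0)$, and is below $2\eps$ at points arbitrarily close to $(0,0)$. The weak Harnack inequality shows that $v^\pm(\rho x,\rho^2t)\to m_\pm$ in $L^1_{\rm loc}(\RR^n\times(-\infty,0))$ as $\rho\to0$. Since $v^+v^-=0$, we get $m_+m_-=0$.

The functions $Z_\rho(x)=\int_{-2}^{-1}u(\rho x,\rho^2t)\,dt$ are bounded, and have bounded Laplacian by \eqref{stefan}. They therefore converge locally uniformly to $m_+-m_-$. The origin stays in the ice, so $Z_\rho(0)\to0$. Thus $m_+=m_-=0$.
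\end{proof}

The last two bounds in the next lemma are known for radial solutions; see \cite{KW}, where the first of them is adapted from \cite{KP}.

\begin{lemma}[Type II bounds]\label{LII}
As $s\to0$, uniformly in $t\in[s,0)$,
\begin{equation}\label{slow}
|\la(t)^n-\la(s)^n|\le o(1)\big(\la(s)^n+(t-s)\la(s)^{n-2}\big),
\end{equation}
\begin{equation}\label{speed2}
\la(s)^2\le2\la(t)^2+o(1)(t-s).
\end{equation}
In particular $\la^2=o(\tau)$. Moreover,
\begin{equation}\label{flat}
\sup z(t)=O(\la(t)^N).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{mono}, $K(s)\cup K(t)\subset B_{C\la(s)}$. Test \eqref{stefan} against a cut-off at scale $\la(s)$ which equals one on this ball. On its support $u=o(1)$ and $e=-\theta+o(1)$, which gives \eqref{slow}. The right-hand side of \eqref{slow} is at most $\la(s)^n/4$ unless $\la(s)^2\le o(1)(t-s)$, and \eqref{speed2} follows.

Let $s_j$ be the first time at which $\la=2^{-j}$. By \eqref{speed2}, $4^j(s_{j+1}-s_j)\to\infty$. Hence \eqref{zdecay} gives $\sup z(s_{j+1})\le o(1)\sup z(s_j)$. As $\sup z$ is nonincreasing, this proves \eqref{flat}.
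\end{proof}

\subsection{The potential}

Let $w_0$ be the Newtonian potential with $\Delta w_0=(1+e(-T))\chi_{B_1}$, and let $w=w_0+\int_{-T}^tu$. Then
\begin{equation}\label{weq}
w_t=u,\qquad\Delta w=1+u-\Theta,\qquad w_t-\Delta w=\Theta-1 .
\end{equation}

\begin{lemma}[The potential almost vanishes on the ice]\label{Lw}
After subtracting from $w$ a fixed harmonic polynomial of degree at most two, the following holds for $t$ near $0$, with $\la=\la(t)$.

\noindent{\em(i)} $|w(0,t)|+|\nabla w(0,t)|=O(\la^N)$, and $|w(\cdot,t)|\le C\la^3$ on $B_{c\la}$.

\noindent{\em(ii)} There is $t'<t$ such that, on $B_{2\Lambda\la}$, we have $\theta(\cdot,t')=1$ and
\begin{equation}\label{wv}
\Big|w(x,t)-\int_{t'}^tv(x,s)\,ds\Big|\le C\la^3 .
\end{equation}
\noindent{\em(iii)} The integral of $\theta(\cdot,t)$ over $\{|w(\cdot,t)|>C\la^3\}$ is $O(\la^N)$. For a receding solution this set does not meet $K(t)$.
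\end{lemma}

\begin{proof}
By \eqref{round} and \eqref{mono}, there is a small $c>0$ such that $\theta=1$ on $B_{2c\la(t)}\times[-T,t]$. There $u=-z$ and $\kappa u_t=\Delta u$. Interior estimates, \eqref{speed} and \eqref{flat} give $|D_x^ju(x,t)|=O(\la(t)^N)$ for $|x|\le c\la(t)$ and $t\ge-T/2$. Also $w(\cdot,-T/2)$ is smooth near $0$, since $\Delta w=\kappa u$ there.

We integrate in time, using \eqref{mono}. We find that $D^3w(\cdot,t)$ is bounded on $B_{c\la(t)}$, and that the second order Taylor polynomial of $w(\cdot,t)$ at $0$ converges to a polynomial $P$, with error $O(\la(t)^N)$. Moreover $\Delta P=\lim\kappa u(0,t)=0$. Subtracting $P$ gives (i).

Choose $t'\in(-T/2,t)$ with $c\la(t')=2\Lambda\la(t)$. Then (ii) follows from (i) at time $t'$ and from \eqref{flat}.

Let $O$ be the set of $x$ such that $v(x,s)\ne0$ for some $s\in(t',t)$. By \eqref{wv}, $|w(\cdot,t)|\le C\la^3$ on $K(t)\setminus O$. For a receding solution $O\cap K(t)=\emptyset$. For an enthalpy solution, split $O$ into countably many Borel sets $O_j$ such that $v(\cdot,s_j)>0$ on $O_j$ for some $s_j\in(t',t)$. Then $\theta(s_j)=0$ on $O_j$, and \eqref{nu} yields
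$$
\int_O\theta(t)\le\sum_j\nu^-_{s_j,t}(O_j)\le\nu^-_{t',t}(\RR^n)\le\kappa\int z(t')=O(\la^N).\qedhere
$$
\end{proof}

From now on $w$ is normalised in this way. We decompose
\begin{equation}\label{fV}
w=f+V,\qquad V(x,t)=\int_{-T}^t\int G(x-y,t-s)\,\Theta(y,s)\,dy\,ds .
\end{equation}
The function $f$ is bounded and solves $f_t-\Delta f=-1$. It is therefore smooth on $B_{1/2}\times[-T/2,0]$, up to the time $t=0$.

\section{Convergence to an ellipsoid}\label{S3}

\subsection{Stationary profiles}

For a closed ellipsoid $E$ centred at $0$, it is classical that $U_E(x)=U_E(0)-\frac12x\cdot A_Ex$ in $E$, where $A_E$ is positive definite with trace one. Set
$$
W_E(x)=U_E(x)-U_E(0)+\tfrac12x\cdot A_Ex .
$$
We use the following known result, which combines \cite[Theorem II]{CKS} with \cite{DF,FS}; see also \cite{EW}.

\smallskip
{\it Let $D\subset\RR^n$ be compact with nonempty interior. Let $W$ have at most quadratic growth, with $\Delta W=1-\chi_D$ in $\RR^n$ and $W=|\nabla W|=0$ on $D$. Then $D=E+\zeta$ for some ellipsoid $E$ centred at $0$ and some $\zeta\in\RR^n$. Moreover $W=W_E(\cdot-\zeta)$, and $W>0$ outside $D$.}

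\smallskip
The matrix $A_E$ and the volume determine $E$. Indeed, if $E$ and $E'$ share both, then $\nabla(W_E-W_{E'})=O(|x|^{-n})$, and integration by parts gives
$$
\int|\nabla(W_E-W_{E'})|^2=-\int_{E'}W_E-\int_EW_{E'}\le0 .
$$

\subsection{The limit shape}

\begin{proposition}[Convergence of the profile]\label{Pshape}
There is an ellipsoid $E$ centred at $0$, with $|E|=\omega$, such that as $t\to0$, with $\la=\la(t)$ and uniformly for bounded $s\le0$,
\begin{align*}
\la^{-2}w(\la x,t+\la^2s)-W_E(x-\zeta(t))&\to0\quad\text{locally uniformly in }x,\\
\theta(\la x,t+\la^2s)-\chi_E(x-\zeta(t))&\to0\quad\text{in }L^1(dx).
\end{align*}
Furthermore,
\begin{equation}\label{moment1}
\int_{-T}^0\la(s)^n|s|^{-\frac n2-1}\,ds<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Take $t_i\to0$ and put $\la_i=\la(t_i)$. Let $W_i(x,s)=\la_i^{-2}w(\la_ix,t_i+\la_i^2s)$, and let $\theta_i,\Theta_i$ be $\theta,\Theta$ in the same variables.

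\step1 Compactness. By \eqref{weq} and Lemma \ref{Lcont}, $\pa_sW_i\to0$ and $\Delta W_i-(1-\theta_i)\to0$, locally uniformly.

Since $w$ and $\Delta w$ are bounded, for each $\rho\le1/2$ there is a polynomial $P_\rho$ of degree at most two with $|w(\cdot,t_i)-P_\rho|\le C\rho^2$ on $B_\rho$. Lemma \ref{Lw}(i) gives $|P_{\la_i}|\le C\la_i^2$ on $B_{\la_i}$. Summing over dyadic scales,
$$
|W_i(x,0)|\le C(1+|x|^2)\log(2+|x|).
$$
Along a subsequence, $W_i(x,s)\to W(x)$ locally uniformly, and $\theta_i(\cdot,s)\rightharpoonup\theta_\infty:=1-\Delta W$. The function $\theta_\infty$ takes values in $[0,1]$, has mass $\omega$ and is supported in $\overline B_\Lambda$. By Liouville's theorem, $W$ is the sum of a quadratic polynomial and the Newtonian potential of $\theta_\infty$.

Lemma \ref{Lw}(iii) gives $\int|W|\theta_\infty=0$. On the other hand $W\in W^{2,p}_{\rm loc}$, so $\nabla W=0$ and $\Delta W=0$ almost everywhere on $\{W=0\}$. Hence $\theta_\infty=\chi_D$, where $D=\{x\in\overline B_\Lambda:W=|\nabla W|=0\}$. This set contains $B_c$. It is therefore an ellipsoid $E+\zeta$, and $W=W_E(\cdot-\zeta)$.

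A weak limit of $[0,1]$-valued functions which is an indicator function is a strong limit. So $\theta_i(\cdot,s)\to\chi_D$ in $L^1$, uniformly for bounded $s$, and $\zeta(t_i)\to\zeta$. It remains to see that $A_E$ does not depend on the sequence.

\step2 The outer field. Fix $R\geq1$, and remove from $W_i$ the recent part of the heat potential:
$$
H_i(s)=W_i(s)-\int_{-R}^se^{(s-s')\Delta}\Theta_i(s')\,ds',\qquad-R<s\le0 .
$$
Then $(\pa_s-\Delta)H_i=-1$. So $H_i$ converges with all its derivatives to $W-\int_0^{R+s}e^{\rho\Delta}\chi_D\,d\rho$. At $(0,0)$ this limit has time derivative $O(1)$ and Hessian $A_E+O(R^{-n/2})$. In the original variables, with $t=t_i$ and $\la=\la_i$,
\begin{align}
f_t(0,t)+\int_{-T}^{t-R\la^2}\!\!\int\pa_\rho G(y,t-s)\Theta\,dy\,ds&=O(1),\label{out1}\\
D^2f(0,t)+\int_{-T}^{t-R\la^2}\!\!\int D^2G(y,t-s)\Theta\,dy\,ds&=A_E+O(R^{-n/2})+o(1).\label{out2}
\end{align}

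\step3 Uniqueness of the limit. For $t_1\le s\le t-R\la^2$ and $y\in K(s)$, \eqref{speed2} gives
$$
\frac{|y|^2}{t-s}\le\delta(t_1,R):=\Lambda^2\Big(\frac2R+o_{t_1\to0}(1)\Big).
$$
Fix $t_1,R_1$ such that $\delta(t_1,R_1)\le1$, and $\theta/2\le\Theta\le2\theta$ after time $t_1$. In this range $-\pa_\rho G\approx\rho^{-n/2-1}$. The times $s<t_1$ give a bounded contribution to \eqref{out1}. Hence
\begin{equation}\label{J}
\limsup_{t\to0}\int_{t_1}^{t-R_1\la(t)^2}\la(s)^n(t-s)^{-\frac n2-1}\,ds<\infty,
\end{equation}
and \eqref{moment1} follows from Fatou's lemma.

Now let $t_2\in(t_1,0)$ and $R\ge R_1$. The traceless part of $D^2G$ is $O(|y|^2\rho^{-n/2-2})$. By \eqref{J}, the times $s>t_2$ contribute at most $C\delta(t_2,R)$ to the traceless part of \eqref{out2}. The remaining terms on the left converge, and their traceless part tends to
\begin{equation}\label{At}
\mathcal A(t_2)=\text{traceless part of }\Big[D^2f(0,0)+\int_{-T}^{t_2}\!\!\int D^2G(y,-s)\Theta\,dy\,ds\Big].
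\end{equation}
Letting $R\to\infty$ and then $t_2\to0$, we obtain $A_E=\frac1n{\rm Id}+\lim_{t_2\to0}\mathcal A(t_2)$. This is independent of the sequence $t_i$.
\end{proof}

For receding solutions, $K(t)\subset\{|w|\le C\la^3\}$, while $W_E>0$ outside $E$. So Proposition \ref{Pshape} proves part 1 of Theorem \ref{T1} in that class. For enthalpy solutions we must still exclude thin spikes of refrozen ice.

\subsection{Inclusions for enthalpy solutions}

Let $b(t)=\la(t)\zeta(t)$ denote the centre of mass.

\begin{proposition}[Inner and outer inclusions]\label{Pincl}
Consider an enthalpy solution and let $\eps\in(0,1)$. For $t$ near $0$,
$$
\theta(\cdot,t)=1\ \text{ on }b(t)+(1-\eps)\la(t)E,\qquad K(t)\subset b(t)+(1+\eps)\la(t)E .
$$
Moreover $|b(t)-b(s)|=o(\la(s))$ as $s\to0$, uniformly in $t\ge s$.
\end{proposition}

\begin{proof}\

\step1 Inner inclusion. By \eqref{wv} and Proposition \ref{Pshape}, $\int_{t'}^tv=o(\la^2)$ on $b+\la E$, and $\theta(t')=1$ there. Apply Lemma \ref{Lholes} on balls of radius $c\eps\la$.

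\step2 Outer inclusion. We use the rescaling of the previous proof, with limit $D=E+\zeta$ and rescaled temperatures $u_i$. Suppose that $u_i(y_i,0)\le0$ and $y_i\to y_*\notin D$.

By \eqref{speed}, $u$ is positive and caloric in the region
$$
\{(y,s):\ s\le t_i,\ |y|>C_1(\la_i+\sqrt{t_i-s}\,)\}.
$$
Take $y_0=C_2e_1$ with $C_2\gg C_1$. The points $(2^j\la_iy_0,\,t_i-2\cdot4^j\la_i^2)$ form a Harnack chain in this region. After $O(|\log\la_i|)$ links the chain reaches a fixed compact subset of $\{u>0\}$. Hence there is $q$, independent of $i$, such that $u_i\ge\la_i^{q}$ on a fixed neighbourhood of $(y_0,-2)$.

Choose a bounded connected open set $\Omega$ containing $y_*$ and $y_0$, whose closure does not meet $D$. On $\Omega\times[-3,0]$ we have $W_i\ge c>0$. By Lemma \ref{Lw}(iii), \eqref{slow} and \eqref{flat}, the $L^2$ norm of $\Theta_i$ on this cylinder is $O(\la_i^N)$. Let $V_i$ be the heat potential of the restriction of $\Theta_i$ to the cylinder. Since $(\pa_s-\Delta)u_i=\pa_s\Theta_i$, the function $h_i=u_i-\pa_sV_i$ is caloric there, and
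$$
\|h_i-u_i\|_{L^2}=\|\pa_sV_i\|_{L^2}=O(\la_i^N).
$$
We have $u_i^-=O(\la_i^N)$ and $h_i^-$ is subcaloric. So $h_i^-=O(\la_i^N)$ on compact subsets of $\Omega\times(-3,0]$. Also $h_i\ge\la_i^q/2$ at some point near $(y_0,-2)$.

The Harnack inequality now gives $h_i\ge2c\la_i^q$ on a fixed cylinder $Q$ with top centre $(y_*,0)$. Therefore $|\{u_i<c\la_i^q\}\cap Q|=O(\la_i^N)$. Lemma \ref{LDG} yields $u_i(y_i,0)>0$ for large $i$, a contradiction.

\step3 Motion of the centre. Consider first $s_i\le t_i$ with $s_i\to0$ and $\la(t_i)/\la(s_i)\to\mu\in[1/2,1]$. By \eqref{flat}, $w(t_i)-w(s_i)\ge-O(\la(s_i)^N)$. Rescale both functions by $\la(s_i)$. If $b_1,b_2$ are the limits of the rescaled centres at times $s_i,t_i$, we obtain
$$
\mu^2W_E\big((x-b_2)/\mu\big)-W_E(x-b_1)\ge0\quad\text{on }\RR^n .
$$
At infinity the left side equals $x\cdot A_E(b_1-b_2)+O(\log|x|)$. Hence $b_1=b_2$. In view of \eqref{mono}, this proves the claim when $\la(t)\ge\la(s)/2$. In general, cut $[s,t]$ at the successive times at which $\la$ has halved, and sum a geometric series.
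\end{proof}

This completes the proof of part 1 of Theorem \ref{T1}.

\section{Quantisation of the melting rates}\label{S4}

We reverse time and write $r(\tau)=\la(-\tau)$. By \eqref{mono} and \eqref{flat},
\begin{equation}\label{amono}
r(\tau)\le(1+o(1))\,r(\sigma)\qquad\text{for }\tau\le\sigma\to0 .
\end{equation}
We take $T$ so small that $\theta/2\le\Theta\le2\theta$ throughout.

\subsection{The equation for the radius}

Set
$$
h_\sigma(\rho)=\int\Theta(y,-\sigma)G(y,\rho)\,dy,\qquad F(\tau)=-f(0,-\tau).
$$
The function $F$ is smooth up to $\tau=0$. We call $F_j$ its Taylor coefficients there. Lemma \ref{Lw}(i) and \eqref{fV} give
\begin{equation}\label{volterra}
\int_\tau^Th_\sigma(\sigma-\tau)\,d\sigma=F(\tau)+O(r(\tau)^N).
\end{equation}
For fixed $j$ and $\rho\in[\sigma/2,\sigma]$,
\begin{equation}\label{kernel}
\frac{(-\pa_\rho)^jh_\sigma(\rho)}{j!}=\Big(\gamma_j+O\Big(\frac{r(\sigma)^2}\sigma\Big)\Big)\frac{\omega\,r(\sigma)^n}{\rho^{n/2+j}},\qquad\gamma_j=(4\pi)^{-\frac n2}\binom{\frac n2+j-1}{j}.
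\end{equation}
Let $g_j(\sigma)$ be the value of the left side at $\rho=\sigma$. Define
$$
m=\sup\Big\{j\in\mathbb N:\int_0^Tr(\sigma)^n\sigma^{-\frac n2-j}\,d\sigma<\infty\Big\},\qquad c_j=\int_0^Tg_j\,d\sigma\quad(j\le m).
$$
By \eqref{moment1}, $1\le m\le\infty$.

Let $p\le m$ be finite. For $\sigma\ge2\tau$, expand $h_\sigma(\sigma-\tau)$ in powers of $\tau$ up to order $p$. Let $R_p(\tau)$ be the integral of the remainder over $2\tau\le\sigma\le T$. Then \eqref{volterra} becomes
\begin{equation}\label{expand}
I(\tau)+R_p(\tau)=F(\tau)-\sum_{j\le p}c_j\tau^j+\sum_{j\le p}\tau^j\int_0^{2\tau}g_j\,d\sigma+O(r^N),
\end{equation}
where $I(\tau)=\int_\tau^{2\tau}h_\sigma(\sigma-\tau)\,d\sigma$. By \eqref{kernel}, for a small $\sigma_0=\sigma_0(p)$,
\begin{equation}\label{Rp}
R_p=\tilde R_p+O(\tau^{p+1}),\qquad\tilde R_p\approx\tau^{p+1}\int_{2\tau}^{\sigma_0}r(\sigma)^n\sigma^{-\frac n2-p-1}\,d\sigma .
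\end{equation}

Put $L=1$ if $n\ge3$, $L=\log(\tau/r^2)$ if $n=2$, and $\Psi=r^2L$. Note that $\Psi=o(\tau)$. For $\tau\le\sigma\le2\tau$, \eqref{round} and \eqref{amono} give
$$
\min\big(1,r(\tau)^n\rho^{-n/2}\big)\lesssim h_\sigma(\rho)\lesssim\min\big(1,r(2\tau)^n\rho^{-n/2}\big).
$$
Therefore
\begin{equation}\label{IPsi}
\Psi(\tau)\lesssim I(\tau)\lesssim\Psi(2\tau).
\end{equation}
In particular, the error $O(r^N)$ in \eqref{expand} is $o(I)$.

\begin{proposition}[Trichotomy]\label{Ptri}
One of the following holds.

\noindent{\em(A)} $n\ge3$, and for some integer $k\ge1$ and some $\beta>0$ we have $I\sim\beta\tau^{k+1}$ and $r^2\approx\tau^{k+1}$.

\noindent{\em(B)} $m<\infty$ and $F_j=c_j$ for $j\le m$. The function $M(\tau)=\int_0^\tau g_m$ satisfies $\tau M'=o(M)$, and
$$
I\sim\tau^mM,\qquad\Psi\approx\tau^mM .
$$
If $n\ge3$, then $m=1$. We set $k=m-1$.

\noindent{\em(C)} $m=\infty$, $F_j=c_j$ for all $j$, and $r=O(\tau^N)$.
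\end{proposition}

\begin{proof}
For finite $p\le m$, both $R_p$ and the last sum in \eqref{expand} are $o(\tau^p)$, by dominated convergence.

\step1 A coefficient does not match. Suppose that $F_q\ne c_q$ for some finite $q\le m$, and take $q$ minimal. Then \eqref{expand} with $p=q$ gives $I\sim\beta\tau^q$, with $\beta=F_q-c_q$ necessarily positive. By \eqref{IPsi}, $\Psi\approx\tau^q$, so $q\ge2$. If $n=2$ this means $r^2\approx\tau^q/|\log\tau|$. Then $\int_0r^2\sigma^{-1-q}=\infty$, contradicting $q\le m$. So $n\ge3$, and (A) holds with $k=q-1$.

If all the coefficients match and $m=\infty$, then $\Psi\lesssim I=o(\tau^p)$ for every $p$. This is (C).

\step2 A moment diverges. Suppose finally that $m<\infty$ and $F_j=c_j$ for $j\le m$. By the definition of $m$ and \eqref{Rp}, $R_m/\tau^{m+1}\to+\infty$. So \eqref{expand} reads
$$
(1+o(1))(I+R_m)=\sum_{j\le m}\tau^j\int_0^{2\tau}g_j\lesssim\tau^mM(2\tau).
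$$
Both $I$ and $R_m$ are positive, and hence $\Psi\lesssim\tau^mM(2\tau)$. It follows that
\begin{equation}\label{Mprime}
\tau M'(\tau)\approx r^n\tau^{1-\frac n2-m}=\frac{(r^2/\tau)^{\frac n2-1}}{L}\,\frac{\Psi}{\tau^m}=o(M(2\tau)).
\end{equation}
Let $q_i=M(2^{-i-1})/M(2^{-i})\in(0,1]$. Then \eqref{Mprime} gives $1-q_i\le o(1)/q_{i-1}$. Since $\int_0g_m(\sigma)\,d\sigma/\sigma=\infty$, the series $\sum2^iM(2^{-i})$ diverges. So $q_i\ge1/4$ for infinitely many $i$. Once this happens for a large $i$, the recursion keeps $q_i\ge1/4$ and forces $q_i\to1$. Thus $M$ is slowly varying, and $\tau M'=o(M)$.

It now follows from \eqref{Rp} that $R_m=o(\tau^mM)$. The terms with $j<m$ in the sum are $o(\tau^mM)$ as well. Hence $I\sim\tau^mM$, and \eqref{IPsi} gives $\Psi\approx\tau^mM$.

If $n\ge3$, we deduce $\tau M'\approx\tau^{(n/2-1)(m-1)}M^{n/2}$. For $m\ge2$ this would make $(\log M)'$ integrable at $0$, whereas $M(0)=0$. So $m=1$.
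\end{proof}

In cases (A) and (B) we therefore have
\begin{equation}\label{regvar}
r(\tau)\approx\tau^{\frac{k+1}2}S(\tau),\qquad S\text{ slowly varying}.
\end{equation}
Here $S=1$ in case (A), and $S\to0$ in case (B). Explicitly, in case (B), $S^2=M$ if $n\ge3$ and $S^2=M/|\log(\tau^{k}M)|$ if $n=2$.

\subsection{The centre of the ellipsoid}

\begin{lemma}\label{Lcentre}
In cases {\em(A)} and {\em(B)}, $r\zeta=\tau^{\frac{k+1}2}\xi+o(r)$ for a fixed $\xi\in\RR^n$. We have $\xi=0$ unless we are in case {\em(A)} with $k$ odd.
\end{lemma}

\begin{proof}
Let $\vec h_\sigma(\rho)=\int\Theta(y,-\sigma)\frac y{2\rho}G(y,\rho)\,dy$. Since $\nabla w(0,t)=O(\la^N)$,
$$
\int_\tau^T\vec h_\sigma(\sigma-\tau)\,d\sigma=-\nabla f(0,-\tau)+o(r).
$$
In the range $\sigma\le2\tau$, substitute $\sigma-\tau=r^2\rho$. The rescaled integrand is bounded by $C\min(\rho^{-1/2},\rho^{-n/2-1})$. By Proposition \ref{Pshape}, this range contributes
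$$
r\big(\nabla U_E(-\zeta)+o(1)\big)=r\big(A_E\zeta+o(1)\big).
$$
Here we used that the limits of $-\zeta$ lie in $E$, because the origin is in the ice.

For $\sigma\ge2\tau$, expand in $\tau$ up to order $p=\lfloor\frac{k+1}2\rfloor$. For $\rho\in[\sigma/2,\sigma]$ we have $|\pa_\rho^j\vec h_\sigma|\lesssim d(\sigma)r(\sigma)\sigma^{-1-j}$, where $d=(r^2/\sigma)^{n/2}\to0$. This range therefore contributes a polynomial of degree at most $p$, up to an error bounded by a multiple of
$$
\tau^p\int_0^{2\tau}d\,r\,\sigma^{-1-p}\,d\sigma+\tau^{p+1}\int_{2\tau}^Td\,r\,\sigma^{-2-p}\,d\sigma .
$$
Both terms are $o(r(\tau))$ by \eqref{regvar}, because $\frac{nk}2+\frac{k+1}2>p$ and $\frac{k+1}2<p+1$.

As $\tau^{p+1}=o(r)$, we conclude that $rA_E\zeta$ is a polynomial of degree at most $p$, up to $o(r)$. Since $\zeta$ is bounded, this polynomial is $O(r)$. The claim follows from \eqref{regvar}.
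\end{proof}

\subsection{Integration of the equation}

We prove part 2 of Theorem \ref{T1}. Case (C) is the alternative $k=\infty$. Put $\ell=\log(1/\tau)$.

\step1 Dimension $n\ge3$. Substitute $\sigma-\tau=r^2\rho$ in $I$. The integrand is bounded by $C\min(1,\rho^{-n/2})$, so Proposition \ref{Pshape} gives
$$
I=r^2\big(U_E(0)-\tfrac12\zeta\cdot A_E\zeta+o(1)\big).
$$
In case (A), Lemma \ref{Lcentre} yields $U_E(0)r^2\sim(\beta+\frac12\xi\cdot A_E\xi)\tau^{k+1}$. This is \eqref{lawk}, and it shows that $\zeta$ converges.

In case (B) we have $\zeta\to0$, so $X=M/U_E(0)\sim r^2/\tau$. By \eqref{kernel},
$$
\frac{dX}{d\ell}\sim-\frac{\gamma_1\omega}{U_E(0)}X^{n/2},\qquad\text{hence}\qquad X^{1-\frac n2}\sim\frac{n(n-2)\,\omega}{4(4\pi)^{n/2}U_E(0)}\,\ell .
$$
This is \eqref{law0}.

\step2 Dimension two, leading order. Only case (B) remains, and $\zeta\to0$. We have
$$
4I(\tau)=\int_{r^2}^\tau r(\tau+\rho)^2\,\frac{d\rho}\rho+O(r^2).
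$$
By \eqref{amono} and \eqref{regvar}, for each $\delta>0$,
$$
(1-o(1))\,r(\tau)^2L\le4I(\tau)\le(1+o(1))\,r((1+\delta)\tau)^2L+C_\delta r(\tau)^2 .
$$
Now $I\sim\tau^mM$, and both $M$ and $L$ are slowly varying. Letting $\delta\to0$ we get $r^2L\sim4\tau^mM$. Set $a=\tau M'$. Then, using \eqref{kernel},
\begin{equation}\label{aML}
a=\frac{r^2}{4\tau^m}\Big(1+O\Big(\frac{r^2}\tau\Big)\Big),\qquad a\sim\frac ML .
\end{equation}
In particular $a$ is slowly varying.

\step3 Dimension two, next order. We can now evaluate each term of \eqref{expand}, with $p=m$, up to $o(\tau^ma)$. For $j<m$,
$$
\tau^j\int_0^{2\tau}g_j\sim\frac{2^{m-j}}{m-j}\,\tau^ma .
$$
Next, $M(2\tau)-M(\tau)\sim a\log2$. Finally,
$$
R_m\sim\int_{2\tau}^T\frac{a(\sigma)\,\tau^{m+1}}{\sigma(\sigma-\tau)}\,d\sigma\sim\tau^ma\log2 .
$$
Hence
\begin{equation}\label{Ifine}
I=\tau^mM+(C_m+o(1))\,\tau^ma,\qquad C_m=\sum_{j<m}\frac{2^{m-j}}{m-j}.
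\end{equation}

We have no pointwise expansion of $I$ to this accuracy, so we average. Multiply \eqref{Ifine} by $\phi=\tau^{-m-1}/M$ and integrate over $(\tau_1,\tau_0)$, with $\tau_0$ fixed. Since $\tau\phi I$ is bounded, Fubini's theorem gives
$$
\int_{\tau_1}^{\tau_0}\phi I\,d\tau=\int_{\tau_1}^{\tau_0}\int_0^{\sigma/2}h_\sigma(\rho)\,\phi(\sigma-\rho)\,d\rho\,d\sigma+O(1).
$$
Because $\tau M'=o(M)$, we have $\phi(\sigma-\rho)/\phi(\sigma)=(1-\rho/\sigma)^{-m-1}+o(\rho/\sigma)$. Also $h_\sigma(\rho)\lesssim r^2/\rho$. By dominated convergence,
$$
\int_0^{\sigma/2}h_\sigma(\rho)\Big(\frac{\phi(\sigma-\rho)}{\phi(\sigma)}-1\Big)d\rho=\frac{r^2}4\big(D_m+o(1)\big),\qquad D_m=\int_0^{1/2}\frac{(1-s)^{-m-1}-1}s\,ds .
$$
For $|y|^2\ll\sigma$ we have $4\pi\int_0^{\sigma/2}G(y,\rho)\,d\rho=\log(2\sigma/|y|^2)-\gamma+o(1)$. The mean of $\log|y|^2$ over $E$ is $2\log c_E-1$. To see this, slice $E$ into the curves $s\,\pa E$. Each carries a multiple of its equilibrium measure and has logarithmic capacity $sc_E$. So Proposition \ref{Pshape} gives
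$$
\int_0^{\sigma/2}h_\sigma(\rho)\,d\rho=\frac{r^2}4\Big(\log\frac{2\sigma}{c_E^2r^2}+1-\gamma+o(1)\Big).
$$
Regard $\mathcal N=-\log M$ as a function of $\ell$, so that $d\mathcal N=(a/M)\,d\ell$. Collecting terms and using \eqref{aML}, we obtain
\begin{equation}\label{ode}
\int^\ell\big(L_*+o(1)\big)\,d\mathcal N=\ell+O(1),\qquad L_*=\log\frac{2\tau}{c_E^2r^2}+1-\gamma+D_m-C_m .
\end{equation}

\step4 Dimension two, conclusion.

\noindent\underline{case $k=0$}: Here $C_1=2$ and $D_1=1+\log2$, so $L_*=\log(4\tau/c_E^2r^2)-\gamma$. By \eqref{aML}, $\mathcal N=L_*-\log L_*+c_*+o(1)$ for some constant $c_*$. Let $s$ be the large root of $s-\log s+c_*=\mathcal N$. Then $L_*=s+o(1)$, and \eqref{ode} becomes $s^2/2-s=\ell+o(s)$. Thus $L_*=\sqrt{2\ell}+1+o(1)$, which is \eqref{law0}.

\noindent\underline{case $k\ge1$}: By \eqref{aML}, $L=k\ell+\mathcal N+\log L+O(1)$. Slow variation gives $\mathcal N=o(\ell)$. So $d\mathcal N/d\ell\sim1/(k\ell)$, and then $L_*=k\ell+O(\log\ell)$. Now \eqref{ode} gives $\int^\ell k\ell'\,d\mathcal N(\ell')=\ell+O(\log^2\ell)$. An integration by parts yields $\mathcal N=\frac1k\log\ell+{\rm const}+o(1)$. Hence
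$$
r^2\sim\frac{4\tau^{k+1}M}{k\ell}\sim c^2\,\tau^{k+1}\ell^{-1-\frac1k},
$$
which is \eqref{lawk}. \qed

\subsection{Exclusion of infinite order}

We prove part 3 of Theorem \ref{T1}. For the Cauchy problem, $\int_{-T}^tu$ is a bounded solution of the heat equation with zero initial data and source $\Theta+e(-T)$. Hence
$$
f(0,t)={\rm const}+\int_0^{t+T}\big(e^{s\Delta}e(-T)\big)(0)\,ds,
$$
which is real analytic at $t=0$. In case (C) we would therefore have $|c_j|\le C^{j+1}$. We show that this is impossible.

Start from $(-\pa_\rho)^jG(y,\rho)=(2\pi)^{-n}\int|\eta|^{2j}e^{-\rho|\eta|^2}\cos(y\cdot\eta)\,d\eta$. Using $|\cos x|\le1$ and $\cos x\ge1-x^2/2$, we get
$$
\Big|\frac{(-\pa_\rho)^jG}{j!}\Big|\le\frac{\gamma_j}{\rho^{n/2+j}},\qquad\frac{(-\pa_\rho)^jG}{j!}\ge\frac{\gamma_j}{\rho^{n/2+j}}\Big(1-\frac{(j+\frac n2)|y|^2}{2n\rho}\Big).
$$
For large $j$, let $\sigma_j=\inf\{\sigma:j\Lambda^2r(\sigma)^2>\sigma\}$. These numbers are positive and decrease to $0$. They satisfy $j\Lambda^2r(\sigma_j)^2=\sigma_j$. As $r(\sigma)\lesssim\sigma$, this implies $\sigma_j\gtrsim1/j$ and $r(\sigma_j)\gtrsim1/j$.

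For $\sigma\le\sigma_j$ and $y\in K(-\sigma)$, the last bracket above is at least $1/2$ when $\rho=\sigma$. Using $r^2\lesssim\sigma$ in the range $\sigma\geq\sigma_j$, we find
\begin{equation}\label{cj}
\frac{c_j}{\omega\gamma_j}\ge\frac14\int_0^{\sigma_j}r^n\sigma^{-\frac n2-j}\,d\sigma-C\sigma_j^{-j},
\end{equation}
with $C$ independent of $j$.

We now argue as in Borel's growth lemma. Put $\delta_j=j^{-1/2}$. There are infinitely many $j$ with $\sigma_{2j}<(1-2\delta_j)\sigma_j$. Otherwise, since $\sum_i\delta_{2^ij}<\infty$, the sequence $(\sigma_{2^ij})_i$ would not tend to zero. For such $j$, consider the interval $[(1-2\delta_j)\sigma_j,(1-\delta_j)\sigma_j]$. On it, $r\gtrsim r(\sigma_{2j})\gtrsim1/j$ by \eqref{mono}, and $\sigma^{-j}\ge e^{\sqrt j}\sigma_j^{-j}$. So the integral in \eqref{cj} is at least $c\,j^{-n-3/2}e^{\sqrt j}\sigma_j^{-j}$.

Since $\gamma_j\ge\gamma_0$, we conclude that $c_j\ge\sigma_j^{-j}$ for infinitely many $j$. As $\sigma_j\to0$, this is the desired contradiction. Theorem \ref{T1} is proved. \qed

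\subsection{Proof of Corollary \ref{C1}}

Condition \eqref{round} is trivial, so it suffices to show that $\la$ decreases near $t=0$.

The temperature extends smoothly to $t=0$ away from the origin. We claim that $u(R,0)\ne0$ for some $R>0$. We use the backward uniqueness theorem of \cite{ESS}: a bounded caloric function in $\{|x|>R_0\}\times(t_0,0]$ which vanishes at $t=0$ vanishes identically. If the claim failed, this theorem and analyticity in $x$ would give $u\equiv0$. Then $\la$ would be constant, which is absurd.

For $t$ near $0$ we have $\la(t)<R$ and $u(R,t)\ne0$. Map $[\la(t),R]$ affinely onto $[0,1]$, remove the first order term by a positive multiplier, and reflect oddly. We obtain a solution of $\psi_t=\alpha(t)\psi_{xx}+c(x,t)\psi$ on $[-1,1]$ which does not vanish at the endpoints. Here $\alpha$ is smooth and positive, and $c$ is bounded on compact time intervals. By Angenent's theorem \cite{A}, the number of zeros of $\psi$ is finite and nonincreasing, and it drops whenever a multiple zero occurs. Each zero of $\dot\la=-u_r(\la,t)$ produces a multiple zero at $x=0$. So $\dot\la$ has constant sign near $t=0$, and this sign is negative. \qed

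\section{The stable regime for the two-phase problem}\label{S5}

\subsection{Universality}

We prove part 1 of Theorem \ref{T2}. By Theorem \ref{T1} it suffices to exclude $1\le k\le\infty$. In all these cases $\la\lesssim\tau$.

Let $x=\sqrt\tau\,e_1$. For $\sigma\ge\tau$ and $y\in K(-\sigma)$ we have $|x-y|^2+\sigma-\tau\gtrsim\sigma$. Differentiating $u=f_t+V_t$ at $(x,-\tau)$ gives
$$
|\nabla u|\lesssim1+\int_\tau^T\sigma^{\frac n2-\frac32}d\sigma\lesssim1,\qquad|u_t|\lesssim1+\int_\tau^T\sigma^{\frac n2-2}d\sigma\lesssim|\log\tau| .
$$
Together with Lemma \ref{Lcont}, this yields $u(\sqrt\tau\,e_1,-\tau)\lesssim\sqrt\tau$.

For a lower bound we use a self-similar barrier, close to those of \cite{FRT} and to the fundamental mode of \cite{HR}. Let $\psi>0$ be the first Dirichlet eigenfunction of $-\Delta+\frac12y\cdot\nabla$ on $\{\delta<|y|<1/\delta\}$. Points have zero capacity for $n\ge2$, so we can fix $\delta$ so small that the eigenvalue $\mu$ is less than $1/2$. The function $\tau^\mu\psi(x/\sqrt\tau)$ is caloric in $\{\delta<|x|/\sqrt\tau<1/\delta\}$ and vanishes on the lateral boundary. For small $\tau$, $u$ is positive and caloric on the closure of this region. By comparison $u(\sqrt\tau\,e_1,-\tau)\gtrsim\tau^\mu$, a contradiction. \qed

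\subsection{Stability}

We prove part 2 of Theorem \ref{T2}. Let $(u_i,\theta_i)$ be enthalpy solutions with $u_i\to u$ uniformly and $\theta_i(-T)=1$ on $B_{\rho_0}$. It suffices to obtain the conclusion for large $i$. We put $\la=0$ for $t\ge0$.

\step1 The bootstrap time. We have $u>0$ for $|x|\ge1/2$, and at $t=T$. The same holds for $u_i$ when $i$ is large, so that $\theta_i(T)=\theta(T)=0$. Integrating \eqref{stefan} backwards from $T$ shows that $\theta_i(t)\rightharpoonup\theta(t)$, uniformly in $t$. In particular $\la_i\to\la$ uniformly.

By \eqref{round} and \eqref{mono}, $u^+=0$ on $B_{c\la(t)}\times[-T,t]$. We apply Lemma \ref{Lholes} to $u_i$ on this ball, and use that $u>0$ outside $K$. This gives $\Lambda_0\geq1$ such that, for every $t_1<0$ and all $i\ge i(t_1)$,
\begin{equation}\label{early}
\theta_i(t)=1\ \text{ on }B_{\la(t)/\Lambda_0},\qquad K_i(t)\subset B_{\Lambda_0\la(t)}\qquad(-T\le t\le t_1).
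\end{equation}

Fix $\Lambda_1\ge8\Lambda_0$ with $B_{8/\Lambda_1}\subset E\subset B_{\Lambda_1/8}$. Let $T_i$ be the supremum of the times $t$ for which there is a point $x$ such that, for all $s\in[-T,t]$,
\begin{equation}\label{boot}
\la_i(s)>0,\qquad\theta_i(s)=1\ \text{ on }B_{\la_i(s)/\Lambda_1}(x),\qquad K_i(s)\subset\overline B_{\Lambda_1\la_i(s)}(x).
\end{equation}
Taking a limit of such centres, we find $x_i$ for which \eqref{boot} holds for all $s<T_i$. By \eqref{early} and the positivity of $u$ for $t>0$, we have $(x_i,T_i)\to(0,0)$.

\step2 Uniformity of the estimates. We apply sections \ref{S2} and \ref{S3} to $u_i$ on $[-T,T_i)$, with origin $x_i$. We claim that Propositions \ref{Pshape} and \ref{Pincl} hold along every sequence of times $t_i<T_i$ with $t_i\to0$, with the ellipsoid $E$ of the reference solution. The integral bound \eqref{moment1} is not needed here. The proofs were written along sequences, and their ingredients are uniform for the following reasons.

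\smallskip
(a) Lemma \ref{Lspeed} uses only \eqref{boot} and $\sup|u_i|$. Its constants do not depend on $i$.

(b) Lemma \ref{Lcont} is replaced by the uniform convergence $u_i\to u$ and the fact that $u(0,0)=0$. Since $\la_i\to\la$ uniformly, \eqref{slow} and \eqref{speed2} hold with $o(1)\to0$ as $s\to0$ and $i\to\infty$. Hence, for each $N$, \eqref{flat} holds for $i\ge i(N)$ with a constant independent of $i$.

(c) In Lemma \ref{Lw}, let $P_i$ be the limit as $t\to T_i$ of the Taylor polynomial of $w_i$ at $x_i$. Its Laplacian is $O(\la_i(T_i)^N)$, and $\la_i(T_i)\lesssim\la_i(t)$. So subtracting the harmonic part of $P_i$ gives the same conclusions. At each fixed time $t_1\in(-T/2,0)$, the Taylor polynomials of $w_i$ converge to that of $w$, by interior estimates. After $t_1$ they change by $O(\la_i(t_1)^N)$. Hence $P_i\to P$.

(d) It follows that $w_i\to w$ and $V_i\to V$ uniformly, so $f_i\to f$ with all derivatives near $(0,0)$. Therefore \eqref{J} holds along the sequence. In \eqref{out2}, the traceless part of $D^2f_i$ and of the contribution of the times $s<t_2$ converges to the matrix $\mathcal A(t_2)$ of the reference solution. So the limit ellipsoid is $E$.

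(e) The Harnack chain in Proposition \ref{Pincl} ends in a compact subset of $\{u>0\}$. There the $u_i$ are uniformly positive.

\smallskip
This proves the claim. Consequently there is $t_1<0$ such that, for large $i$ and $t_1\le s\le t<T_i$,
\begin{equation}\label{improved}
\begin{gathered}
\theta_i(s)=1\ \text{ on }b_i(s)+\tfrac12\la_i(s)E,\qquad K_i(s)\subset b_i(s)+2\la_i(s)E,\\
|b_i(t)-b_i(s)|\le\la_i(s)/\Lambda_1 .
\end{gathered}
\end{equation}

\step3 Closing the bootstrap. Suppose that $\la_i(T_i)>0$ for infinitely many $i$, and let $x_i'=b_i(T_i)$. Then $x_i'\to0$. We use \eqref{early} for $s\le t_1$ and \eqref{improved} for $s\ge t_1$. For large $i$, they show that \eqref{boot} holds for all $s<T_i$ with the centre $x_i'$ and the better constant $\Lambda_1/2$.

At time $T_i$, the inner condition persists by weak continuity, and the outer one by the strong maximum principle. Now use the continuity of $u_i$ and $\la_i$ for the outer ball, and Lemma \ref{Lholes} for the inner ball. They show that \eqref{boot} holds with centre $x_i'$ and constant $\Lambda_1$ slightly beyond $T_i$. This contradicts the definition of $T_i$.

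Thus $\la_i(T_i)=0$, and $(u_i,\theta_i)$ melts roundly at $(x_i,T_i)$. By part 1 it obeys \eqref{law0} for some ellipsoid $E_i$. Step 2, with $t_i$ close enough to $T_i$, gives $E_i\to E$.

Finally, $\theta_i(T_i)=0$ and $u_i(T_i)\ge0$. By \eqref{zdecay} and \eqref{nu}, $z_i$ and $\theta_i$ vanish for all later times. So $u_i$ is then caloric, and it is positive by the strong maximum principle. Theorem \ref{T2} is proved. \qed

\appendix
\section{Two local lemmas for enthalpy solutions}\label{app}

The first lemma adapts the usual nondegeneracy argument for the obstacle problem.

\begin{lemma}[No holes]\label{Lholes}
Let $s<t$. Assume that $\theta(\cdot,s)=1$ and $\int_s^tu^+<\rho^2/2n$ on $B_{2\rho}(x)$. Then $\theta=1$ on $B_\rho(x)\times[s,t]$.
\end{lemma}

\begin{proof}
Let $U=\int_s^tu^+$. On $B_{2\rho}(x)$ we have $u^+(s)=0$, so $\Delta U\ge\nu^+_{s,t}$. Suppose that $U(y)>0$. Then $u(\cdot,s')>0$ near $y$ for some $s'\in(s,t)$. By \eqref{nu}, near $y$,
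$$
\nu^+_{s,t}\ge\nu^+_{s,s'}\ge\theta(s)-\theta(s')=1 .
$$
Thus $\Delta U\ge1$ on $\{U>0\}\cap B_{2\rho}(x)$. If $U(y)>0$ for some $y\in B_\rho(x)$, the maximum principle for $U-|\cdot-y|^2/2n$ would give $U\ge\rho^2/2n$ somewhere on $\pa B_\rho(y)$. Hence $U=0$ on $B_\rho(x)$. So $\nu^+_{s,t}=0$ there, and $\theta$ cannot decrease.
\end{proof}

The second is a De Giorgi lemma of the kind used in \cite{CE}.

\begin{lemma}[Positivity from a measure bound]\label{LDG}
Let $Q_\rho=B_\rho\times(-\rho^2,0]$. There is $c>0$, depending on $n,\kappa,\rho$ and $\sup|u|$, such that if $0<\mu<1$ and $|\{u<\mu\}\cap Q_\rho|\le c\mu^{n+2}$, then $u\ge\mu/2$ on $Q_{\rho/2}$.
\end{lemma}

\begin{proof}
The temperature is a nondecreasing Lipschitz function $\beta(e)$ of the enthalpy. For $l\in[\mu/2,\mu]$, put $\mathcal B(e)=\int_e^\infty(l-\beta(e'))^+de'$. Then
$$
((l-u)^+)^2\lesssim\mathcal B(e)\lesssim\chi_{\{u<l\}} .
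$$
Let $\varphi$ be a cut-off vanishing on the parabolic boundary. Testing \eqref{stefan} against $(l-u)^+\varphi^2$ gives, for $g=(l-u)^+\varphi$,
$$
\sup_t\int g^2+\iint|\nabla g|^2\lesssim\big(\|\nabla\varphi\|_\infty^2+\|\varphi_t\|_\infty\big)\,\big|\{u<l\}\cap{\rm supp}\,\varphi\big| .
$$
Let $l_j=(1+2^{-j})\mu/2$, $\rho_j=(1+2^{-j})\rho/2$ and $Y_j=|\{u<l_j\}\cap Q_{\rho_j}|$. The parabolic Sobolev inequality yields
$$
Y_{j+1}\le C\,16^j\mu^{-2}\,Y_j^{1+\frac2{n+2}} .
$$
Hence $Y_j\to0$ if $Y_0\le c\mu^{n+2}$.
\end{proof}

\end{document}
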